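\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Mthm}[thm]{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Jst}{J_{\mathrm{st}}}
\setenumerate[1]{label={(\arabic*)}}

\begin{document}

\title[Infinitely Many Knotted Symplectic Embeddings]{Convex Domains with Infinitely Many Knotted Symplectic Embeddings}
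\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth convex domain in $\bbR^4$, arbitrarily close to a ball, into which every cube in an interval of sizes has infinitely many inequivalent symplectic embeddings. The same domain has infinitely many inequivalent embeddings into a dilate of itself.
\end{abstract}

\maketitle

\section{Introduction}

In dimension four, symplectic embeddings of a ball into a ball are unique up to isotopy \cite{McD}, and so are embeddings of a concave toric domain into a convex one \cite{CG}. For other domains uniqueness can fail in a strong sense. Following \cite{GU}, we call two symplectic embeddings $\varphi,\varphi'$ of a compact set $X$ into an open set $V$ \emph{equivalent} if a symplectomorphism of $V$ carries $\varphi(X)$ onto $\varphi'(X)$. No condition is imposed on this symplectomorphism near $\partial V$. Embeddings of a compact set are always defined on a neighborhood of it.

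Put $\mu_j=\pi|z_j|^2$ on $\bbC^2$. We write $B(c)=\{\mu_1+\mu_2\leq c\}$ for the ball, $P(c,c)=\{\mu_1,\mu_2\leq c\}$ for the cube, $X^\circ$ for the interior of $X$, and $cX=\{\sqrt c\,z\mid z\in X\}$. The closest earlier results on non-uniqueness are the following.

\begin{itemize}
\item \cite{FHW} For $1<c<2$, the inclusion $P(1,1)\subset P(c,c)^\circ$ is not isotopic to its composition with the coordinate swap. The proof uses symplectic homology. See \cite{Hind} for polydisks in a ball and \cite{Coyne} for the swap on convex toric domains.

\item \cite{GU} Many toric domains $X$, including the cube and domains arbitrarily close to a ball, have an embedding $X\to\alpha X^\circ$ that is \emph{knotted}, that is, inequivalent to the inclusion. The proof uses filtered equivariant symplectic homology.

\item \cite{BMS,Sch} Brendel, Mikhalkin and Schlenk have announced that $P(1,1)$ has infinitely many non-isotopic embeddings into $B(3)^\circ$. For $c>1$ their statement gives at least $k$ classes of embeddings of $P(c,c)$, provided $c-1$ is small in terms of $k$. The proof uses exotic Lagrangian tori.
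\end{itemize}

The infinite family in the last item occurs at one critical size. To our knowledge, it has been open whether a convex domain can receive infinitely many inequivalent embeddings of a convex domain in a way that survives changes of size and shape. It has likewise been open whether a convex domain can be knotted in a dilate of itself in infinitely many ways. We answer both questions affirmatively. Let $T=\{\mu_1=\mu_2=1\}$ be the Clifford torus, which lies in $\partial B(2)$.

\begin{Mthm}\label{Main}
Let $X$ be a compact set with $P(1,1)\subset X\subset B(2)$ and $X\cap\partial B(2)=T$. There exist a smooth strongly convex domain $Y$, arbitrarily $C^\infty$-close to $B(2)$, a number $\lambda>1$, and symplectic embeddings $\varphi_1,\varphi_2,\ldots\colon X\to Y^\circ$ that are pairwise inequivalent in every open set $V$ with $Y^\circ\subset V\subset\lambda Y$.
\end{Mthm}

Here \emph{strongly convex} means that the boundary has positive definite second fundamental form. A \emph{convex toric domain} is a set $(\mu_1,\mu_2)^{-1}(\Omega)$, where $\Omega\subset\bbR^2$ is a convex body invariant under the reflections in both axes.

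\begin{exmp}
The theorem applies to the cube $P(1,1)$ and to the complex $\ell^p$-balls $\{\mu_1^{p/2}+\mu_2^{p/2}\leq2\}$ with $p>2$. It also applies to $\{\mu_1+\mu_2+\epsilon(\mu_1-\mu_2)^2\leq 2\}$ for small $\epsilon>0$. In the last case both source and target are small perturbations of the same ball.
\end{exmp}

The domain $Y$ is a ball with four shallow dents along Hopf circles and a low ridge along $T$. The embeddings are the iterates of one map $\Phi$, which lifts a Dehn twist of the four-punctured sphere through the Hopf fibration. Each dent forces a holomorphic sphere of area less than $2$ through any given point of a compactification. An embedded copy of $T$ then determines a conjugacy class of cyclic subgroups of a free group. The ridge prevents symplectomorphisms of the target from undoing the twist.

Several ingredients are borrowed. The area estimate by disjoint balls is Gromov's \cite{Gro}. Stretching the neck along the corner torus of a polydisk is a technique of Hind and Lisi \cite{HL}, and the threshold $2$ is that of \cite{FHW}. Braids of intersection points on a divisor are used to study symplectic mapping class groups in \cite{Evans}. Iterating one symmetry and proving that it acts aperiodically on an invariant is the scheme used for Lagrangian fillings in \cite{CasalsGao,GSW}.

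In Section \ref{sec2}, we define the free group invariant (Lemma \ref{invariance}) and give two criteria for a set to avoid the holomorphic spheres (Lemmas \ref{screen} and \ref{stretch}). In Section \ref{sec3}, we show that $\Phi^n(X)$ can be carried onto $\Phi^m(X)$ only if $n$ divides $m$ (Theorem \ref{divides}). This implies Main Theorem \ref{Main}. Section \ref{sec4} treats dilates, isotopy classes, and symplectomorphism groups of open convex domains.

\section{Holomorphic Spheres and a Free Group Invariant}\label{sec2}

Let $\rho=\mu_1+\mu_2$, let $\Jst$ be the standard complex structure, and let $\pr\colon\bbC^2\setminus\{0\}\to\bbP=\bbC P^1$ be the projection. We regard functions on $\bbP$ as functions on $\bbC^2\setminus\{0\}$.

\subsection{Compactification}

For $1\leq i\leq4$, put
\[
v_i=\left(\cos\tfrac{(2i-3)\pi}{8},\ \sin\tfrac{(2i-3)\pi}{8}\right),\qquad p_i=\pr(v_i),\qquad \rho_i(z)=\pi|\langle z,v_i\rangle|^2 .
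\]
The closed disks $\Delta_i=\{\rho_i/\rho\geq0.99\}\subset\bbP$ are centered at the $p_i$ and pairwise disjoint. Let $R=2.01$, fix $b\in(1.999,2)$, and set
\[
U=\{\rho<R,\ \rho_1<b,\ \ldots,\ \rho_4<b\}.
\]
This set is convex and contains $B(b)^\circ$. Since $0.99R<b$, the face $\{\rho_i=b\}$ of $\overline U$ lies over $\Delta_i^\circ$. Over the complement of the $\Delta_i^\circ$, the set $U$ agrees with $B(R)^\circ$.

The functions $\rho$ and $\rho_i$ generate commuting circle actions. Collapsing each face of $\overline U$ by its circle action gives a closed symplectic manifold $(M,\omega)$; see \cite{Ler}. Near the $i$th face, $M$ is modeled on the toric manifold with moment polygon $\{x,y\geq0,\ x\leq b,\ x+y\leq R\}$. Thus $M$ is $\bbC P^2$ blown up at four points of the line at infinity, and
\[
D:=M\setminus U=L\cup E_1\cup\dots\cup E_4,\qquad [L]=H-E_1-\dots-E_4 .
\]
The line class $H$ has area $R$, and the exceptional spheres $E_i$ have area $R-b$. The closure $\ell_i$ of $\bbC v_i\cap U$ is a symplectic sphere in the class $A_i=H-E_i$, of area $b$.

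Let $\cJ$ be the space of $\omega$-compatible almost complex structures on $M$ for which $L$ and the $E_i$ are holomorphic. The sphere $E_i$ meets $L$ and $\ell_i$ orthogonally. Hence there is a $J_*\in\cJ$ for which all the $\ell_i$ are holomorphic too.

The map $J\mapsto(J+J_*)^{-1}(J-J_*)$ identifies the compatible structures on a tangent space with a convex set. Preserving a given $J_*$-complex line is a linear condition in this chart. We therefore regard $\cJ$ as convex. A compatible structure given near a compact subset of $U$ extends from that subset to an element of $\cJ$ by a partition of unity. The extensions form a convex set, and they can be chosen smoothly in families. We use these facts freely.

\subsection{Four Spheres Through a Point}

We use positivity of intersections, the adjunction formula and Gromov compactness as in \cite{MS}.

\begin{prop}\label{spheres}
For every $J\in\cJ$ and $x\in U$, there is a unique $J$-holomorphic sphere $S_i=S_i(J,x)$ of class $A_i$ through $x$. It is embedded and depends smoothly on $(J,x)$. It meets $E_i$ once transversally and misses the other components of $D$. For $i\neq j$, the spheres $S_i$ and $S_j$ meet only at $x$, and do so transversally.
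\end{prop}

\begin{proof}
Call $C\cdot H=C\cdot L+\sum_jC\cdot E_j$ the \emph{degree} of a nonconstant $J$-holomorphic sphere $C$. If $C\not\subset D$, then every summand is nonnegative. One of them is positive, because $\omega$ is exact on $U$. Covers of $L$ have positive degree, and covers of $E_j$ have degree $0$.

Consider a genus zero stable map of class $A_i$ through $x$. Its total degree is $1$, and it has a nonconstant component $C$ through $x$. So $C$ has degree $1$, and the other nonconstant components cover exceptional spheres. Their total class is $\sum_j n_jE_j$ with $n_j\geq0$. Then
\[
0\leq C\cdot L=\Big(A_i-\sum_jn_jE_j\Big)\cdot L=-\sum_jn_j .
\]
Hence there are no other nonconstant components. It follows that the spheres of class $A_i$ through $x$ form a compact space as $(J,x)$ varies in a compact family.

These spheres are simple. They are embedded by adjunction, since $A_i^2=0$ and $c_1(A_i)=2$. At most one passes through $x$, since $A_i^2=0$. An embedded sphere with trivial normal bundle is automatically regular, also with one point constraint \cite{HLS}. So over any smooth path in $\cJ\times U$ the moduli space is a covering space. It is nonempty over $(J_*,0)$, where it consists of $\ell_i$. This proves existence and smooth dependence. The remaining claims follow from $A_i\cdot L=0$, $A_i\cdot E_j=\delta_{ij}$, and $A_i\cdot A_j=1$ for $i\neq j$.
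\end{proof}

\subsection{The Invariant}

Put
\[
Z(J,x)=U\setminus\bigcup_iS_i(J,x),\qquad F=\pi_1\big(\bbP\setminus\{p_1,\ldots,p_4\}\big).
\]
For $R'<R$ close to $R$, let $Q$ be the part of $\{\rho=R'\}$ that lies over $\bbP\setminus\bigcup_i\Delta_i^\circ$. As $R'\to R$, the set $Q$ converges in $M$ to a subset of $L$. So $Q\subset Z(J,x)$ for $R'$ close to $R$, uniformly on compact families of pairs $(J,x)$.

Let $(J_t,x_t)$, $t\in[0,1]$, be a smooth path. Replace the point $x_t\in M$ by its sphere of tangent directions. By Proposition \ref{spheres}, the four spheres become disjoint, neatly embedded disks that vary smoothly with $t$. They are transverse to the $E_i$ and avoid $L$. The isotopy extension theorem, applied with a vector field tangent to the $E_i$ and vanishing near $L$, gives a smooth family of diffeomorphisms
\begin{equation}\label{trivialize}
G_t\colon Z(J_0,x_0)\longrightarrow Z(J_t,x_t),\qquad G_0=\mathrm{id},\qquad G_t=\mathrm{id}\text{ near }L .
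\end{equation}

The space $Z(J_*,0)$ is a bundle of punctured disks over $\bbP\setminus\{p_1,\ldots,p_4\}$, so $Q\subset Z(J_*,0)$ is a homotopy equivalence. By \eqref{trivialize}, the same holds for every $Z(J,x)$ when $R'$ is close to $R$.

\begin{defn}
Let $\kappa\colon W\to U$ be a continuous map from a connected finite complex. The triple $(J,x,\kappa)$ is \emph{clear} if $\kappa(W)\subset Z(J,x)$. In this case, $\theta(J,x,\kappa)$ is the composition
\[
\pi_1(W)\xrightarrow{\ \kappa_*\ }\pi_1\big(Z(J,x)\big)\cong\pi_1(Q)\xrightarrow{\ \pr_*\ }F .
\]
It is defined up to conjugation in $F$, and equalities between such homomorphisms are understood in this sense.
\end{defn}

Call a symplectomorphism $G$ of $\bbC^2$ a \emph{lift} of a diffeomorphism $h$ of $\bbP$ if it satisfies the following conditions. It preserves $\rho$, and it covers $h$ on $\{\rho\geq\frac12\}$. The map $h$ permutes the disks $\Delta_i$. On the part of $\{\rho\geq\frac12\}$ over each $\Delta_i$, the map $G$ agrees with a unitary map.

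A lift preserves $U$ and intertwines the circle actions near the faces. It therefore extends from $U$ to a symplectomorphism of $M$ that preserves $L$ and permutes the $E_i$.

\begin{lem}\label{invariance}
The homomorphism $\theta$ has the following properties.
\begin{enumerate}[label=\emph{(\arabic*)}]
\item It is constant along smooth paths of clear triples.
\item If all the $\ell_i$ are $J$-holomorphic, then $\theta(J,0,\kappa)=(\pr\circ\kappa)_*$.
\item If $G$ is a lift of $h$, then $\theta(G_*J,G(x),G\circ\kappa)=h_*\circ\theta(J,x,\kappa)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), the maps $G_t^{-1}\circ\kappa_t$ from \eqref{trivialize} form a homotopy, and $G_t$ fixes $Q$. In (2), uniqueness gives $S_i(J,0)=\ell_i$, so $\pr$ is defined on all of $Z(J,0)$ and avoids the $p_i$. In (3), the map $G$ carries the four spheres of $(J,x)$ to those of $(G_*J,G(x))$, preserves $Q$, and covers $h$ on $Q$.
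\end{proof}

\subsection{Area Bounds Yield Clear Triples}

A \emph{$J$-ball of capacity $c$ at $y$} is a symplectic embedding $j\colon B(c)^\circ\to U$ with $j(0)=y$ and $j^*J=\Jst$. By Lelong's inequality, a nonconstant proper holomorphic curve in such a ball that passes through $y$ has area at least $c$. Since $S_i$ has area $b$, we obtain the first criterion.

\begin{lem}\label{screen}
If there are disjoint $J$-balls at $x$ and $y$ whose capacities add up to more than $b$, then $y\in Z(J,x)$. \qed
\end{lem}

The second criterion uses neck stretching, for which we refer to \cite{BEHWZ}, \cite[\S2]{CM} and \cite[\S2]{DGI}. Let $\Lambda\subset U$ be a Lagrangian torus. Let $N\subset U$ be a closed Weinstein neighborhood of $\Lambda$, identified with a codisk bundle of a flat metric. Fix a compatible structure $J_N$ near $N$ that is cylindrical near a cosphere bundle in $N^\circ$. If $J\in\cJ$ equals $J_N$ on $N$, let $J^\tau\in\cJ$ be the structure with a neck of length $\tau$ along this cosphere bundle. It equals $J$ outside $N$.

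\begin{lem}\label{stretch}
Suppose that the standard Liouville form of $\bbC^2$ has integer periods on $\Lambda$. Let $(J_t,x_t)$, $t\in[0,1]$, be a smooth path in $\cJ\times U$ with $J_t=J_N$ on $N$. Suppose that for each $t$ there is a $J_t$-ball at $x_t$, disjoint from $N$, of capacity greater than $1$. Then $\Lambda\subset Z(J_t^\tau,x_t)$ for all $t$, once $\tau$ is large enough.
\end{lem}

\begin{proof}
Otherwise there are $i$, $\tau_k\to\infty$ and $t_k\to t$ such that $S_i(J_{t_k}^{\tau_k},x_{t_k})$ meets $\Lambda$. By SFT compactness \cite{BEHWZ,CM}, a subsequence converges to a genus zero building. Its top level lies in $M\setminus\Lambda$, its middle levels in $\bbR\times S^*\Lambda$, and its bottom level in $T^*\Lambda$. The bottom level has a nonconstant component, because the spheres meet $\Lambda$. The nonconstant top components compactify to surfaces with boundary, possibly empty, on $\Lambda$. Their $\omega$-areas are positive and add up to $b$.

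Define the degree of a top component as its intersection number with $L+\sum_jE_j$. As in Proposition \ref{spheres}, the degrees are nonnegative and add up to $1$.

Form the graph whose vertices are the components and whose edges are the matched pairs of punctures. It is a forest, since the genus is zero. A nonconstant bottom component has punctures by exactness, so the tree containing it has at least two leaves. These leaves are planes. A flat torus has no contractible closed geodesic, so every plane lies in the top level.

One of the two planes has degree $0$. It is not contained in $D$, so it is disjoint from $D$ and lies in $U$. By Stokes' theorem, its area is a positive integer. Since $b<2$, this area is $1$, and the other top components have total area $b-1<1$. Thus every top component has area at most $1$. But some nonconstant top component passes through $x_t$, and it has area greater than $1$ by Lelong's inequality. This is a contradiction.
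\end{proof}

\section{Infinitely Many Embeddings from a Dehn Twist}\label{sec3}

Define functions $a,a'\colon\bbP\to[0,1]$ by
\[
a=\frac{|z_2|^2}{|z|^2},\qquad a'=\frac{|z_1-z_2|^2}{2|z|^2}.
\]
The great circles $d=\{a=\frac12\}$ and $e=\{a'=\frac12\}$ cut $\bbP$ into four lunes, centered at $p_1,\ldots,p_4$. The hemisphere $\{a<\frac12\}$ contains $p_1,p_2$, and the hemisphere $\{a'<\frac12\}$ contains $p_2,p_3$. On each $\Delta_i$, both $a$ and $a'$ take values outside $[\frac14,\frac34]$. Put
\[
\Sigma=\{\tfrac25\leq a\leq\tfrac35\}\cup\{\tfrac25\leq a'\leq\tfrac35\},\qquad
\Sigma^+=\{\tfrac13\leq a\leq\tfrac23\}\cup\{\tfrac13\leq a'\leq\tfrac23\}.
\]

Fix a smooth function $g_1\colon\bbP\to[0,1]$ that vanishes outside $\{\frac13<a<\frac23\}$ and has $g_1^{-1}(1)=d$. Fix a smooth function $g_2\colon\bbP\to[-1,1]$ that equals $1$ on $\Sigma^+$ and $-1$ on the $\Delta_i$. The target domain is
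\begin{equation}\label{target}
Y=\{0\}\cup\{\rho\leq 2+\epsilon_1g_1+\epsilon_2g_2\}.
\end{equation}
As $\epsilon_1,\epsilon_2\to0$, it converges smoothly to $B(2)$. In particular, it is strongly convex for small parameters.

Fix a smooth function $\beta$ that vanishes near $0$ and equals $1$ on $[\frac12,\infty)$. Let $k$ be a smooth function with $k(t)=0$ for $t\leq\frac25$ and $k(t)=t$ for $t\geq\frac35$. Let $\Phi^t$ be the Hamiltonian flow of $\beta(\rho)\,\rho\,k(a')$, and put $\Phi=\Phi^1$. This flow fixes $0$ and preserves $\rho$ and $a'$.

On $\{\rho\geq\frac12\}$, the flow covers the rotation of each level circle of $a'$ by $tk'(a')$ full turns. On either side of the band $\{\frac25<a'<\frac35\}$ it is unitary there, with time-one map the identity. So $\Phi$ is a lift of a Dehn twist about $e$.

\begin{thm}\label{divides}
Let $\widehat X\subset B(2)$ be a convex toric domain with $\widehat X\cap\partial B(2)=T$. For every $\epsilon_1\in(0,10^{-3})$ and every sufficiently small $\epsilon_2>0$, there is a $\lambda>1$ with the following properties.
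\begin{enumerate}[label=\emph{(\arabic*)}]
\item $\Phi^n(\lambda\widehat X)\subset Y^\circ$ for all $n\in\bbZ$.
\item Let $X$ be compact with $P(1,1)\subset X\subset\widehat X$, and let $m,n\geq1$. If a symplectic embedding $\Psi\colon Y^\circ\to\lambda Y$ carries $\Phi^n(X)$ onto $\Phi^m(X)$, then $n$ divides $m$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Main Theorem \ref{Main}]
Let $\widehat X$ be the smallest convex toric domain containing $X$. It is defined by the convex hull of the points $(\pm\mu_1(z),\pm\mu_2(z))$ with $z\in X$. So it lies in $B(2)$ and meets $\partial B(2)$ exactly in $T$. Put $\varphi_n=\Phi^n|_X$. If $1\leq m<n$, a symplectomorphism of $V$ carrying $\varphi_n(X)$ onto $\varphi_m(X)$ would restrict to an embedding of $Y^\circ$ that contradicts Theorem \ref{divides}.
\end{proof}

Base $F$ at a point of $d\cap e$. The boundaries of the four lunes give generators with
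\[
F=\langle x_1,x_2,x_3,x_4\mid x_1x_2x_3x_4=1\rangle,\qquad d=x_1x_2,\qquad e=x_2x_3 .
\]
A Dehn twist about $e$ fixes $x_1,x_4$ and conjugates $x_2,x_3$ by $e^{\pm1}$. Reversing the flow if necessary, we take the sign to be positive. Then $\Phi^n(T)$ is a union of Hopf circles over a curve in the conjugacy class of
\[
c_n=x_1e^nx_2e^{-n}.
\]

Let $\Xi^t$ be the Hamiltonian flow of $\beta(\rho)\,\rho\,k_0(a)$, where $k_0$ is smooth, $k_0(t)=t/2$ for $t\leq\frac14$, and $k_0(t)=0$ for $t\geq\frac13$. It preserves $\rho$ and $a$. On $\{\rho\geq\frac12,\ a\leq\frac14\}$ we have $\Xi^1(z_1,z_2)=(z_1,-z_2)$. So $\Xi^1$ is a lift of a half twist that exchanges $\Delta_1$ and $\Delta_2$ and is supported in $\{a\leq\frac13\}$. Let $\sigma$ be the induced automorphism of $F$. It fixes $d$ and $x_3$, and it sends $x_2$ to a conjugate of $x_1$.

Let $K$ be the part of $\{\rho=2\}$ that lies over $\Sigma$. It contains all the tori $\Phi^n(T)$. Since $\Sigma$ is a deformation retract of the punctured sphere, $\pr_*\colon\pi_1(K)\to F$ is onto. Its kernel is central and generated by the class $f$ of a Hopf circle.

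We will attach to every symplectic embedding $\Psi\colon Y^\circ\to\lambda Y$ a homomorphism $\theta_\Psi\colon\pi_1(K)\to F$. Part (2) of Theorem \ref{divides} then follows from the next three propositions.

\begin{prop}\label{ridge}
For every $w\in\pi_1(T)$, the elements $\theta_\Psi(w)$ and $\sigma(\theta_\Psi(w))$ are conjugate.
\end{prop}

\begin{prop}\label{match}
If $\Psi$ carries $\Phi^n(X)$ onto $\Phi^m(X)$, then $\theta_\Psi$ maps $\pi_1(\Phi^n(T))$ onto a conjugate of $\langle c_m\rangle$.
\end{prop}

\begin{prop}\label{algebra}
Let $m,n\geq1$. If a homomorphism $\pi_1(K)\to F$ satisfies the conclusions of Propositions \ref{ridge} and \ref{match}, then $n$ divides $m$.
\end{prop}

\subsection{Preparation}\label{prep}

Put
\[
T'=\{\rho=2+\tfrac{\epsilon_1}2,\ a=\tfrac12\},\qquad K^+=K\cup\{2\leq\rho\leq2+\tfrac{\epsilon_1}2,\ a=\tfrac12\}.
\]
Radial projection is a deformation retraction of $K^+$ onto $K$ that takes $T'$ to $T$. We choose constants in the following order.

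\begin{enumerate}[label=(\alph*)]
\item Choose $r_1>0$ such that the closed $r_1$-neighborhood of $T'$ lies in $\{2<\rho<2+\epsilon_1g_1\}$. This set lies over $\Sigma^+$, hence in $Y^\circ$.

\item Take $0<\epsilon_2<\min\{10^{-3},\pi r_1^2/10\}$ so small that the part of $\widehat X$ outside $\{\frac13<a<\frac23\}$ lies in $B(2-\epsilon_2)^\circ$. Then $\widehat X\subset Y^\circ$.

\item Choose $r>0$ such that the closed $r$-neighborhood of $K^+$ lies in $Y^\circ\setminus B(2-\epsilon_2)$. We also require that, on every closed ball of radius $3r$ centered on $\{\rho=2\}$, we have $|\rho-2|\leq\epsilon_2/2$, and each of $a,a'$ varies by less than $\frac1{15}$.

\item Choose $0<\delta<\min\{\epsilon_2,\pi r^2/2\}$, and put $s=2-\epsilon_2-\delta$ and $b=2-\epsilon_2+\delta$. Use this $b$ in Section \ref{sec2}. Then
\begin{equation}\label{gap}
B(s)\subset Y^\circ,\qquad Y\subset U,\qquad s+\pi r^2>b .
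\end{equation}

\item Choose $\lambda>1$ such that
\[
\lambda Y\subset U,\qquad\lambda\widehat X\subset Y^\circ,\qquad 2\lambda<2+\epsilon_2,\qquad\lambda(2+\epsilon_2)<s+\pi r_1^2 .
\]
\end{enumerate}

Part (1) of Theorem \ref{divides} now follows, since
\[
\Phi^n(\lambda\widehat X)\subset\lambda\widehat X\cup B(\tfrac12)\cup\{\rho\leq2\lambda,\ \tfrac25\leq a'\leq\tfrac35\}\subset Y^\circ .
\]

Let $O$ be the part of $\{|\rho-2|\leq\epsilon_2/2\}$ that lies over $\Sigma^+$. It is a compact subset of $Y^\circ\setminus B(s)$. Fix a compact set $C\subset Y^\circ$ containing $B(s)$, $O$, and the two neighborhoods in (a) and (c). A structure $J\in\cJ$ is \emph{adapted} to an embedding $\iota\colon Y^\circ\to U$ if $J=\iota_*\Jst$ on $\iota(C)$.

\begin{defn}
Let $\Psi\colon Y^\circ\to\lambda Y$ be a symplectic embedding, and let $J$ be adapted to $\Psi$. By \eqref{gap} and Lemma \ref{screen}, the triple $(J,\Psi(0),\Psi|_{K^+})$ is clear. We put
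\[
\theta_\Psi=\theta(J,\Psi(0),\Psi|_{K^+})\colon\pi_1(K)=\pi_1(K^+)\longrightarrow F .
\]
\end{defn}

By Lemma \ref{invariance} (1), $\theta_\Psi$ does not depend on $J$ and is constant under smooth isotopies of $\Psi$. Patching $\Jst$ with $J_*$ gives a structure adapted to the inclusion for which the $\ell_i$ are holomorphic. So Lemma \ref{invariance} (2) gives
\begin{equation}\label{incl}
\theta_{\mathrm{incl}}=\pr_* .
\end{equation}

The derivatives of $\Phi^t$ are unbounded in $t$, but the radius $r$ works for all times.

\begin{lem}\label{uniform}
Let $y\in K$ and $t\in\bbR$, and let $B'$ be the closed ball of radius $3r$ centered at $\Phi^{-t}(y)$. Then $\Phi^t(B')\subset O$.
\end{lem}

\begin{proof}
The bound on $\rho$ holds because the flow preserves $\rho$. If $B'$ meets $\{\frac25\leq a'\leq\frac35\}$, then it lies in $\{\frac13\leq a'\leq\frac23\}$, which the flow preserves. Otherwise $\Phi^t$ is unitary on $B'$. Then $\Phi^t(B')$ is the round ball of radius $3r$ about $y$, which lies over $\Sigma^+$ by (c).
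\end{proof}

Let $\cN_u$ be the closed $u$-neighborhood of $T$. The next lemma computes $\theta_\Psi$ on $\Phi^n(T)$ with structures that are arbitrary near the torus.

\begin{lem}\label{compare}
Put $\psi=\Psi\circ\Phi^n$. Suppose that $J\in\cJ$ equals $\psi_*\Jst$ on $\psi\big(B(s)\cup(\cN_{3r}\setminus\cN_r^\circ)\big)$. Then $(J,\Psi(0),\psi|_T)$ is clear, and
\[
\theta(J,\Psi(0),\psi|_T)=\theta_\Psi\circ(\Phi^n|_T)_* .
\]
\end{lem}

\begin{proof}
The hypothesis makes sense, because $\Phi^n$ preserves $B(s)$ and maps $\cN_{3r}$ into $O$ by Lemma \ref{uniform}. Suppose that $S_i(J,\Psi(0))$ meets $\psi(T)$. It is connected and passes through $\psi(0)=\Psi(0)$, so it contains a point $\psi(y)$ with $y$ at distance $2r$ from $T$. There are disjoint $J$-balls of capacities $s$ and $\pi r^2$ at $\psi(0)$ and $\psi(y)$. This contradicts \eqref{gap} and Lemma \ref{screen}. Hence the triple is clear. The structures in the hypothesis form a convex set, so it suffices to prove the formula for one of them.

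Choose a smooth path $J_t\in\cJ$, $0\leq t\leq n$, with $J_t=\Psi_*\Phi^t_*\Jst$ on $\Psi(C)$. Then $J_0$ is adapted to $\Psi$, and $J_n$ satisfies the hypothesis. The map $\Psi\circ\Phi^t$ gives a $J_t$-ball of capacity $s$ at $\Psi(0)$, with image $\Psi(B(s)^\circ)$. By Lemma \ref{uniform}, it also gives a $J_t$-ball of capacity $\pi r^2$ inside $\Psi(O)$ at every point of $\Psi(K)$. So $(J_t,\Psi(0),\psi|_T)$ is clear for all $t$, and Lemma \ref{invariance} (1) applies.
\end{proof}

\subsection{Proof of Proposition \ref{ridge}}

By (e), we can choose $c_0$ with
\[
\frac{b}{s+\pi r_1^2}<c_0<\frac{b}{\lambda(2+\epsilon_2)}<1 .
\]
Let $\iota\colon Y^\circ\to U$ be an embedding with $\iota^*\omega=c\,\omega$ for a constant $c\geq c_0$, and let $J$ be adapted to $\iota$. For each $y\in T'$, there are disjoint $J$-balls of capacities $cs$ and $c\pi r_1^2$ at $\iota(0)$ and $\iota(y)$. By Lemma \ref{screen}, the homomorphism
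\[
\theta'(\iota)=\theta(J,\iota(0),\iota|_{T'})
\]
is defined. It is independent of $J$ and constant along smooth paths of such embeddings.

The path $\sqrt c\,\Psi$, $c_0\leq c\leq1$, stays in $U$. It joins $\Psi$ to an embedding $\iota_0$ with image in $c_0\lambda Y$. The part of $c_0\lambda Y$ over $\{a\leq\frac13\}$ satisfies $\rho\leq c_0\lambda(2+\epsilon_2)<b$, because $g_1=0$ there. The flow $\Xi^t$ preserves $B(b)^\circ\subset U$ and fixes $\{\rho\geq\frac12,\ a\geq\frac13\}$ pointwise. Therefore $\Xi^t\circ\iota_0$ has image in $U$ for all $t$. By Lemma \ref{invariance} (3),
\[
\theta'(\Psi)=\theta'(\iota_0)=\theta'(\Xi^1\circ\iota_0)=\sigma\circ\theta'(\iota_0)=\sigma\circ\theta'(\Psi).
\]
Finally, $\theta'(\Psi)$ is the restriction of $\theta_\Psi$ to $\pi_1(T')$, and $T'$ is homotopic to $T$ in $K^+$. \qed

\subsection{Proof of Proposition \ref{match}}

We use two published results.
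\begin{itemize}
\item \cite{DR} If a Lagrangian torus in the closed ball $B(2)$ has minimal positive disk area $1$, then it lies in $\partial B(2)$.
\item \cite{CG} Any two symplectic embeddings of a closed ball into the interior of a convex toric domain in $\bbR^4$ are isotopic through such embeddings.
\end{itemize}

Put $\psi_0=\Phi^m$ and $\psi_1=\Psi\circ\Phi^n$. The map $\chi=\psi_0^{-1}\circ\psi_1$ is a symplectic embedding of a neighborhood of $X$, and $\chi(X)=X$. Every loop in $T$ bounds a disk in $P(1,1)\subset X$. So the disk areas of $\chi(T)$, like those of $T$, form the group $\bbZ$. By \cite{DR}, $\chi(T)\subset X\cap\partial B(2)=T$. Hence $\chi$ restricts to a diffeomorphism of $T$. Put
\[
\Lambda=\psi_0(T)=\psi_1(T).
\]
The Liouville form has integer periods on $\Lambda$.

The set $X^\flat=\lambda\widehat X\cap B(2)$ is a convex toric domain. Its interior contains $X\setminus T$ and is disjoint from $T$. Both $B(1)$ and $\chi(B(1))$ lie in $X\setminus T$. So for some $c\in(1,s)$, the inclusion and $\chi$ both embed $B(c)$ into the interior of $X^\flat$. Join them by \cite{CG} and apply $\psi_0$. By part (1) of Theorem \ref{divides}, we obtain a smooth path of symplectic embeddings
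\[
j_t\colon B(c)\to U\setminus\Lambda,\qquad j_0=\psi_0|_{B(c)},\qquad j_1=\psi_1|_{B(c)} .
\]

Choose a Weinstein neighborhood $N$ of $\Lambda$ that lies in $\psi_0(\cN_r^\circ)\cap\psi_1(\cN_r^\circ)$ and misses all the balls $j_t(B(c))$. Choose a smooth path $J_t\in\cJ$ such that
\begin{enumerate}
\item $J_t=J_N$ on $N$, and $J_t=(j_t)_*\Jst$ on $j_t(B(c))$;
\item for $i=0,1$, we have $J_i=(\psi_i)_*\Jst$ on $\psi_i\big(B(s)\cup(\cN_{3r}\setminus\cN_r^\circ)\big)$.
\end{enumerate}
By Lemma \ref{stretch}, the triples $(J_t^\tau,j_t(0),\psi_1|_T)$ are clear for all $t$ when $\tau$ is large. Stretching changes the structures only in $N$, so (2) also holds for $J_0^\tau$ and $J_1^\tau$. We apply Lemma \ref{compare} to $(\Psi,n)$ at $t=1$, and to the inclusion and $m$ at $t=0$. With \eqref{incl}, this gives
\begin{align*}
\theta_\Psi\circ(\Phi^n|_T)_*&=\theta(J_1^\tau,\Psi(0),\psi_1|_T)=\theta(J_0^\tau,0,\psi_0\circ\chi|_T)\\
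&=\pr_*\circ(\Phi^m|_T)_*\circ(\chi|_T)_* .
\end{align*}
Since $(\chi|_T)_*$ is an automorphism, the image of the right side is conjugate to $\langle c_m\rangle$. \qed

\subsection{Proof of Proposition \ref{algebra}}

The group $F$ is free on $d,x_2,x_3$. Let $\overline F$ be its quotient by the normal closure of $d$, which is free on $x_2,x_3$. The group $[\overline F,\overline F]/[\overline F,[\overline F,\overline F]]$ is infinite cyclic, generated by $[x_3,x_2]=x_3x_2x_3^{-1}x_2^{-1}$.

Let $F_0\subset F$ be the preimage of $[\overline F,\overline F]$. It consists of the elements whose homology class is a multiple of that of $d$. We obtain a homomorphism
\[
\nu\colon F_0\to\bbZ,\qquad\nu(d)=0,\qquad\nu([x_3,x_2])=1 .
\]
It is invariant under conjugation by $F$ and vanishes on $[F,[F,F]]$. The automorphism $\sigma$ descends to $\overline F$, where $x_1=x_2^{-1}$. It acts on the abelianization of $\overline F$ with determinant $-1$, so $\nu\circ\sigma=-\nu$. Moreover,
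\begin{equation}\label{cn}
c_n=x_1[e^n,x_2]\,x_2\equiv d\,[x_3,x_2]^n\pmod{[F,[F,F]]} .
\end{equation}
In particular, $c_n\in F_0$ and $\nu(c_n)=n$.

Let $\vartheta\colon\pi_1(K)\to F$ satisfy the two conclusions. The first one gives
\begin{equation}\label{vanish}
\nu(\vartheta(w))=0\qquad\text{whenever }w\in\pi_1(T)\text{ and }\vartheta(w)\in F_0 .
\end{equation}
The class $f$ lies in both $\pi_1(T)$ and $\pi_1(\Phi^n(T))$. By the second conclusion, $\vartheta(f)$ is conjugate to $c_m^j$ for some $j$. Then \eqref{vanish} gives $jm=0$, so $\vartheta(f)=1$.

Thus $\vartheta$ descends to an endomorphism of $F$, and $\vartheta(c_n)$ is conjugate to $c_m^{\pm1}$. Since $d$ and $c_n$ are homologous, $\vartheta(d)\in F_0$. By \eqref{vanish}, $\nu(\vartheta(d))=0$. Applying $\nu\circ\vartheta$ to \eqref{cn}, we get
\[
\pm m=n\cdot\nu\big([\vartheta(x_3),\vartheta(x_2)]\big).
\]
Hence $n$ divides $m$. This proves Proposition \ref{algebra}, and with it Theorem \ref{divides}. \qed

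\section{Applications}\label{sec4}

We first record the two statements in the abstract.

\begin{cor}
There are a smooth strongly convex domain $Y$, arbitrarily $C^\infty$-close to $B(2)$, and a number $\lambda>1$ such that $P(c,c)$ has infinitely many pairwise inequivalent symplectic embeddings into $Y^\circ$ for every $c\in[\lambda^{-1},1]$.
\end{cor}

\begin{proof}
Apply Main Theorem \ref{Main} to $X=P(1,1)$ and $V=c^{-1}Y^\circ$, and rescale.
\end{proof}

\begin{cor}
The domain $Y$ can be chosen so that, for all $\alpha$ in a nonempty open subinterval of $(1,\infty)$, there are infinitely many pairwise inequivalent symplectic embeddings $Y\to\alpha Y^\circ$.
\end{cor}

\begin{proof}
Fix a small $\epsilon_1$. Let $\widehat X$ be the smallest convex toric domain containing $\{\rho\leq2-\frac12\epsilon_1(1-g_1)\}$. Since $g_1^{-1}(1)=d$, it meets $\partial B(2)$ exactly in $T$. Take $\epsilon_2$ and $\lambda$ from Theorem \ref{divides}, with $Y$ strongly convex. Put $\alpha_0=1+\frac12(\epsilon_1+\epsilon_2)$ and $X=\alpha_0^{-1}Y$. We have
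\[
\alpha_0^{-1}(2+\epsilon_1g_1+\epsilon_2g_2)\leq2-\tfrac12\epsilon_1(1-g_1),
\]
with equality on $d$. So $T\subset X\subset\widehat X$. Being convex, $X$ contains the convex hull $P(1,1)$ of $T$. By Theorem \ref{divides}, the embeddings $\Phi^n|_X$ with $n\geq1$ are pairwise inequivalent in $\alpha X^\circ$ for $\alpha_0\leq\alpha\leq\lambda\alpha_0$. Rescaling replaces $X$ by $Y$.
\end{proof}

For isotopy classes, the source may be perturbed freely as well as the target.

\begin{cor}
In the setting of Theorem \ref{divides}, let $X'$ be compact with $P(1,1)\subset X'\subset\lambda\widehat X$, and let $V$ be open with $Y^\circ\subset V\subset\lambda Y$. Then the isotopy classes of symplectic embeddings $X'\to V$ form infinitely many orbits under the symplectomorphism group of $V$.
\end{cor}

\begin{proof}
Suppose that $\Psi$ is a symplectomorphism of $V$ and that $\Psi\circ\Phi^n|_{X'}$ is isotopic to $\Phi^m|_{X'}$, where $1\leq m<n$. Since the cube is convex, the restriction of this isotopy to $P(1,1)$ extends to a compactly supported Hamiltonian isotopy of $V$. Then a symplectomorphism of $V$ carries $\Phi^n(P(1,1))$ onto $\Phi^m(P(1,1))$, which contradicts Theorem \ref{divides}.
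\end{proof}

The group of compactly supported symplectomorphisms of an open convex domain in $\bbR^4$ is connected \cite{Gro,MS}. Without the support condition the situation is different. If we remove the ridge, then $\Phi$ preserves the target, and the invariant detects it.

\begin{cor}
There is a smooth strongly convex domain $Y_0$, arbitrarily $C^\infty$-close to $B(2)$, such that the group of symplectomorphisms of $Y_0^\circ$ modulo symplectic isotopy contains a free group of rank two.
\end{cor}

\begin{proof}
Let $Y_0$ be the domain \eqref{target} with $\epsilon_1=0$ and $\epsilon_2>0$ small. The definition of $\theta_\Psi$, its isotopy invariance, and \eqref{incl} use only the choices (c) and (d) of Section \ref{prep}. So they apply to symplectomorphisms of $Y_0^\circ$, with $K^+=K$.

Define $\Phi_d$ as we defined $\Phi$, with $a$ in place of $a'$. Both maps preserve $Y_0$, since $g_2$ is constant on $\Sigma$. A word $G$ in $\Phi_d$ and $\Phi$ is a lift of the same word $h$ in the Dehn twists about $d$ and $e$. By Lemma \ref{invariance} (3) and \eqref{incl}, we have $\theta_G=h_*\circ\pr_*$.

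If $G$ is symplectically isotopic to the identity, then $h_*$ is an inner automorphism of $F$. The mapping class group of the four-punctured sphere embeds in $\mathrm{Out}(F)$, and Dehn twists about two curves with geometric intersection number $2$ generate a free group of rank two \cite[Theorems 8.8 and 3.14]{FM}. Hence the word is trivial.
\end{proof}

\begin{rmk}
Our target domains are invariant under the Hopf action, but they are not toric. The argument does not decide whether a ball or a polydisk can receive infinitely many inequivalent embeddings of every cube in an interval of sizes.
\end{rmk}

\end{document}
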